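# A hydrodynamic limit for moving suspensions at fixed volume fraction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $n$ inertialess rigid particles moving freely in a three-dimensional Stokes flow, and let $n\to\infty$ at a fixed volume fraction $\lambda$, which need not be small. For locally periodic or locally quasiperiodic initial configurations, we prove convergence at rate $n^{-1/3}$ to a closed non-Newtonian system. Its viscosity is computed from a microstructure that is itself deformed by the flow. Convergence holds as long as the limit stays smooth, and the separation of the particles at positive times is part of the conclusion. For small fixed $\lambda$ we deduce Einstein's formula, and its second-order correction, along the evolution.

## 1. Introduction

Let $n\gg1$ rigid particles fill a fraction $\lambda$ of a viscous fluid. The basic problem of suspension rheology is to replace this system by a continuum model.

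**Known results.** The problem is well understood when the particle positions are prescribed. Duerinckx and Gloria [5] proved that an effective viscosity exists. Gérard-Varet and Höfer [11] proved Einstein's formula $1+\frac52\lambda$ under two mild separation hypotheses. Higher-order terms are treated in [6, 10], and Batchelor's sedimentation formula in [8]. These theorems do not say which configurations the motion produces, or whether it preserves their hypotheses.

For moving particles, the known derivations require $\lambda\to0$ as $n\to\infty$.

- Höfer [13] and Mecherbet [18] derived the transport-Stokes system.
- Höfer and Schubert [15] captured Einstein's correction, with error $O(\lambda^2|\log\lambda|)$, for well-separated data with $\lambda\log n\to0$. They expect the optimal error to be $O(\lambda^2)$. They also note that at fixed $\lambda$ their method does not control interparticle distances, even for very short times.
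- Duerinckx [4] treated non-spherical particles when $\lambda\log n\ll1$.

Beyond this accuracy the microstructure matters, and a mean-field description fails [4, 14]. A locally periodic model at finite concentration was obtained by formal expansions by Lévy and Sanchez-Palencia [17]. The rigorous coupling of homogenization with microstructure dynamics is called "a completely open problem" in [4], and open "even in the semi-dilute regime" in [7].

**New results.** We solve this problem for locally periodic and locally quasiperiodic data.

- Theorem 1 gives the hydrodynamic limit with no smallness assumption on $\lambda$. It allows general shapes and any number of particles per cell. For equal spheres it covers every $\lambda$ below close packing.
- Theorem 2 gives Einstein's formula along the evolution at small fixed $\lambda$, with the sharp error $O(\lambda^2)$. It also gives an explicit non-Newtonian model that is correct through order $\lambda^2$.

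We work on the torus, and outside the dilute regime we construct the limit solution only locally in time. Data disordered at all scales, such as Poisson-type configurations, are not covered. In particular, our theorems do not contain those of [4, 15], which allow general well-separated data.

**Method.** The factor $\log n$ in earlier work arises because the velocity gradient is a singular integral of the particle stresses, and singular integrals are unbounded on $L^\infty$. We embed the configuration in the family of all its shifts, indexed by a point $b$ of a torus, and pull this family back to one periodic geometry. Derivatives in $b$ commute with the singular integrals. The energy estimate therefore improves to a Sobolev estimate in $b$, which is uniform over all particles. The particle size then enters the Stokes operator only through explicit Fourier multipliers.

Several ingredients are borrowed: the doubling of variables from geometric optics and unfolding [3, 16], the pull-back to a fixed geometry [1, 20], and the translation argument for smoothness [9].

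## 2. Setting and results

### 2.1. The particle system

Write $\mathbb T^3=\mathbb R^3/\mathbb Z^3$, $Q=[0,1)^3$, $(\nabla u)_{il}=\partial_lu_i$ and $Du=\operatorname{sym}\nabla u$. Let $\mathrm{Sym}_0$ denote the symmetric trace-free matrices.

Fix shapes $K_1,\dots,K_m$. Each is the closure of a bounded smooth domain with connected boundary and barycentre $0$. Fix buoyancies $g_j\in\mathbb R^3$ and put $g=\sum_j|K_j|g_j$. Fix a smooth force $f(t,x)$ with $\int_{\mathbb T^3}f=-g$, so that the total force vanishes.

For $\varepsilon=1/N$, consider $n=mN^3$ disjoint particles in $\mathbb T^3$,
$$K_{k,j}=X_{k,j}+\varepsilon R_{k,j}K_j,\qquad R_{k,j}\in SO(3).$$
Here $k\in\mathbb Z^3$, with $X_{k+Nl,j}=X_{k,j}+l$ and $R_{k+Nl,j}=R_{k,j}$. The volume fraction $\lambda=\sum_j|K_j|$ is independent of $N$.

Call $u\in H^1(\mathbb T^3)$ *admissible* if $\operatorname{div}u=0$, and $Du=0$ on the particles. The velocity $u_\varepsilon$ is the admissible field of mean zero such that
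$$2\int Du_\varepsilon:Du'=\int\Big(f+\sum_{k,j}g_j\mathbf 1_{K_{k,j}}\Big)\cdot u'\quad\text{for all admissible }u'.\tag{1}$$
This is the Stokes system with no-slip conditions and with balance of force and torque on each particle. Each particle moves with the rigid velocity $u_\varepsilon|_{K_{k,j}}$. As is standard, this defines an ODE that is well posed while the particles are disjoint [4, §1.4].

### 2.2. Arrays

Fix $d\ge0$ and a real $d\times3$ matrix $\alpha$ such that, for some $c,\nu>0$,
$$|\alpha^Tq+l|\ge c(1+|q|)^{-\nu}\quad\text{for all }(q,l)\in(\mathbb Z^d\times\mathbb Z^3)\setminus\{0\}.\tag{2}$$
Almost every $\alpha$ has this property. The periodic case is $d=0$, in which $\alpha$ and the phase $\omega$ below are absent.

An *array* $Z=(F,Y,R)$ consists of a matrix $F$ with $\det F>0$ and smooth maps $Y_j:\mathbb T^d\to\mathbb R^3$ and $R_j:\mathbb T^d\to SO(3)$. We require that, for every $\omega\in\mathbb T^d$, the bodies
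$$Fk+Y_j(\omega+\alpha k)+R_j(\omega+\alpha k)K_j,\qquad k\in\mathbb Z^3,\quad 1\le j\le m,$$
be disjoint. A function $\psi(\omega,z)$ is *stationary* if $\psi(\omega,z+Fk)=\psi(\omega+\alpha k,z)$. Its mean is
$$\langle\psi\rangle=\int_{\mathbb T^d\times Q}\psi(\omega,Fy)\,d\omega\,dy.$$

Let $A$ be a trace-free matrix. The *cell problem* is to minimize $\langle|\operatorname{sym}H|^2\rangle$ over stationary square-integrable gradients $H=\nabla_zU$ such that
$$\langle H\rangle=A,\qquad\operatorname{tr}H=0,\qquad\operatorname{sym}H=0\text{ on the bodies}.$$
It has a unique minimizer $\nabla U_A$ (§3.1). The effective viscosity $\mathbb B(Z)$ is the symmetric operator on $\mathrm{Sym}_0$ defined by $E:\mathbb B(Z)E=\langle|DU_E|^2\rangle$.

### 2.3. The limit system

Let $M=\mathbb T^3\times\mathbb T^d$, with points $b=(a,\omega)$. A *state* is a smooth triple $(\Phi,Y,R)$, where $\Phi$ is a diffeomorphism of $\mathbb T^3$ with $\Phi-\mathrm{id}$ periodic and $Y_j,R_j$ are defined on $M$, such that
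$$Z(a)=\big(\nabla\Phi(a),Y(a,\cdot),R(a,\cdot)\big)$$
is an array for every $a$. Its density $\rho$ is defined by $\rho\circ\Phi=1/\det\nabla\Phi$.

A *smooth solution* of the limit system is a smooth path of states that satisfies
$$\partial_t\Phi=u\circ\Phi,\tag{3}$$
$$-\operatorname{div}\big(2\,\mathbb B(Z\circ\Phi^{-1})Du\big)+\nabla\varpi=f+\rho g,\qquad\operatorname{div}u=0,\qquad\int u=0,\tag{4}$$
$$\text{the bodies of }Z(t,a)\text{ move with velocity }U_A+\text{const},\qquad A=\nabla u(t,\Phi(t,a)).\tag{5}$$
Equation (4) is understood weakly. Condition (5) is imposed for each $t$ and almost every $(a,\omega)$. The constant may depend on $(t,a,\omega)$, but it is the same for all bodies.

For $d=0$, (5) is the motion of $m$ bodies in a deforming periodic box, as in Stokesian dynamics simulations [2]. The stress in (4) thus depends on the history of $\nabla u$ along trajectories.

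We need a topological condition on the initial state. A state is *untangled* if its field of arrays can be deformed smoothly, keeping the bodies disjoint, into a constant array with bodies
$$k+K_j^*,\qquad K_j^*=c_j+\delta K_j\subset(0,1)^3.$$
During the deformation the shapes may be dilated by a common factor, and $F(a)$ need not be a gradient. We call the sets $k+K_j^*$ the *reference particles*.

For example, take balls, a map $\Phi$ smoothly isotopic to the identity, and $Y_j=\nabla\Phi\,\eta_j$ with distinct $\eta_j\in(0,1)^3$. Such a state is untangled: shrink the balls, then run the isotopy. It remains untangled under any smooth modulation of the $Y_j$ smaller than half the minimal gap.

With $\Phi=\mathrm{id}$, any finite configuration of disjoint balls in the torus can serve as the cell. The face-centred cubic cell gives every $\lambda<\pi/\sqrt{18}$. For small enough balls, every smooth positive probability density $\rho$ occurs, by Moser's theorem [19].

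### 2.4. Main theorem

Obtain $\alpha_\varepsilon$ by rounding the entries of $\alpha$ to $\varepsilon\mathbb Z$. Put $\alpha_0=\alpha$ and $b_k^\varepsilon=(\varepsilon k,\alpha_\varepsilon k)$.

**Theorem 1.** *Let $(\Phi^0,Y^0,R^0)$ be an untangled state.*

*(a) For some $T>0$, system (3)–(5) has a smooth solution on $[0,T]$ with this initial value. Smooth solutions are unique up to adding a common function of $(t,a)$ to all the $Y_j$.*

*(b) Take a smooth solution with this initial value on any interval $[0,T]$. Start the particles at*
$$X_{k,j}(0)=\Phi^0(\varepsilon k)+\varepsilon Y_j^0(b_k^\varepsilon),\qquad R_{k,j}(0)=R_j^0(b_k^\varepsilon).$$
*There is $C$ such that, for all large $N$, the particle dynamics exists on $[0,T]$ and all gaps stay at least $\varepsilon/C$. On $[0,T]$ the errors*
$$e_{k,j}=X_{k,j}(t)-\Phi(t,\varepsilon k)-\varepsilon Y_j(t,b_k^\varepsilon)$$
*satisfy*
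$$|e_{k,j}|+|R_{k,j}(t)-R_j(t,b_k^\varepsilon)|\le C\varepsilon,\qquad|e_{k,j}-e_{k',j'}|\le C\varepsilon^2(1+|k-k'|).\tag{6}$$
*Moreover, with $W_\infty$ the $\infty$-Wasserstein distance,*
$$\|u_\varepsilon-u\|_{L^2(\mathbb T^3)}+W_\infty\Big(\frac1n\sum_{k,j}\delta_{X_{k,j}},\,\rho\Big)\le C\varepsilon.\tag{7}$$

The second bound in (6) says that the limit system predicts the arrangement around every particle with relative error $O(\varepsilon)$.

### 2.5. Einstein's formula along the evolution

Now let $d=0$, let all $K_j$ be balls of radius $r$, and let $g_j=g/\lambda$ with $g$ fixed. Each particle then has weight $g/n$, as in [15]. Take $\Phi^0$ smoothly isotopic to the identity, $R_j^0=I$ and $Y_j^0=\nabla\Phi^0\eta_j$. The points $\eta_j\in(0,1)^3$ are arbitrary subject to
$$d_{ij}:=\operatorname{dist}(\eta_i-\eta_j,\mathbb Z^3)\ge c_0m^{-1/3}\qquad(i\ne j).\tag{8}$$

For $E\in\mathrm{Sym}_0$, let $\mathsf k(z)E$ be the decaying divergence-free solution of $-\Delta\chi+\nabla\varpi=2\operatorname{div}(E\delta_0)$ in $\mathbb R^3$. Let $\mathsf k_F(z)E$ be the mean-zero solution on $\mathbb R^3/F\mathbb Z^3$. The kernel $\mathsf k$ is odd and homogeneous of degree $-2$. By Ewald summation [12], $\mathsf k_F-\mathsf k$ is smooth in $(F,z)$ for $z\notin F(\mathbb Z^3\setminus\{0\})$.

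With $\phi=\lambda/\det F$ the local volume fraction, define operators on $\mathrm{Sym}_0$ by
$$\mathbb M(F)=\frac{\det F}{m^2}\Big(m\,D(\mathsf k_F-\mathsf k)(0)+\sum_{i\ne j}D\mathsf k_F(F\eta_i-F\eta_j)\Big),$$
$$\mathbb B_1(F)=1+\tfrac52\phi,\qquad\mathbb B_2(F)=1+\tfrac52\phi+\tfrac{25}4\phi^2\,\mathbb M(F).$$
Lattice sums of this kind appear in the static theory [10].

**Theorem 2.** *Put $\ell=1+\log m$. For every $T>0$ there are $c,C>0$, depending only on $T,f,g,\Phi^0,c_0$, such that the following holds if $\lambda\ell\le c$.*

*The limit system has a smooth solution on $[0,T]$, so Theorem 1(b) applies. For $i=1,2$, system (3)–(4) with $\mathbb B(Z)$ replaced by $\mathbb B_i(\nabla\Phi)$ has a solution $(\Phi_i,u_i)$ on $[0,T]$ starting at $\Phi^0$, and*
$$\limsup_{N\to\infty}\ \sup_{t\le T}\Big(\max_{k,j}|X_{k,j}-\Phi_i(t,\varepsilon k)|+\|u_\varepsilon-u_i\|_{L^2}\Big)\le\begin{cases}C\lambda^2\ell,&i=1,\\ C(\lambda^{8/3}+\lambda^3\ell^2),&i=2.\end{cases}$$

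For $i=1$ the model is Einstein's:
$$\partial_t\rho+u\cdot\nabla\rho=0,\qquad-\operatorname{div}\big((2+5\lambda\rho)Du\big)+\nabla\varpi=f+\rho g.$$
The smallness condition involves the number of particles per cell instead of the total number. Section 7 shows that the order $\lambda^2$ is sharp.

## 3. Tools

### 3.1. Extension and the cell problem

**Lemma 3.** *Fix a small $\varrho>0$. For every divergence-free $w\in H^1(K_j)$ there is a divergence-free $\tilde w\in H^1(\mathbb R^3)$, depending linearly on $Dw$ and supported within distance $\varrho$ of $K_j$, such that*
$$D\tilde w=Dw\text{ on }K_j,\qquad\|\nabla\tilde w\|_{L^2}\le C_\varrho\|Dw\|_{L^2(K_j)}.$$

*Proof.* This is the standard construction, used also in [11]. Subtract a rigid motion so that Korn's inequality controls the $H^1$ norm. Extend and cut off. The resulting divergence is supported in a smooth connected collar and has integral zero. Remove it with the Bogovskii operator of the collar. ∎

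The estimate is invariant under rigid motions and dilations.

Apply the lemma to $w=Az$ on each body of an array. Then $A-\nabla\sum\tilde w$ is a competitor in the cell problem. By Fourier series, every stationary gradient of mean $A$ satisfies
$$\langle|\operatorname{sym}H|^2\rangle\ge|\operatorname{sym}A|^2+\tfrac12\langle|H-A|^2\rangle.$$
So the minimizer exists and is unique, and $1\le\mathbb B(Z)\le C$ on compact families of arrays. The skew part of $A$ only adds a rigid rotation to $U_A$.

### 3.2. Equivariant functions

Let $\varepsilon=1/N$ or $\varepsilon=0$. A function on $M\times\mathbb R^3$ is *$\varepsilon$-equivariant* if
$$W(b,y+k)=W(b+b_k^\varepsilon,y)\qquad(k\in\mathbb Z^3).$$
We identify it with its restriction to $M\times Q$, which is arbitrary.

If $\varepsilon>0$, then $W(b,\cdot)$ is $N$-periodic. It is therefore a function of $\xi=\varepsilon y\in\mathbb T^3$. We call this torus the *fibre* over $b$. We have
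$$\nabla_\xi=\varepsilon^{-1}\nabla_y,\qquad\int_{M\times Q}W=\int_M\int_{\mathbb T^3}W\,d\xi\,db.$$

Let $\mathcal H^s=L^2(Q;H^s(M))$ with norm $\|\cdot\|_s$, and $\mathcal H^\infty=\bigcap_s\mathcal H^s$. Let $\mathcal C^s=C(\bar Q;H^s(M))$ with norm $|\cdot|_s$. From now on $s$ is any integer greater than $(3+d)/2$. Then $\mathcal C^s$ is a Banach algebra on which smooth functions act smoothly by composition, and
$$\|VW\|_s\le C|V|_s\|W\|_s,\qquad\mathcal H^s\subset C(M;L^2(Q)).$$

The functions
$$e^{2\pi i(p\cdot a+q\cdot\omega+\theta_\varepsilon\cdot y)},\qquad\theta_\varepsilon=\varepsilon p+\alpha_\varepsilon^Tq+l,\qquad(p,q,l)\in\mathbb Z^3\times\mathbb Z^d\times\mathbb Z^3,$$
are $\varepsilon$-equivariant and form an orthonormal basis of $\mathcal H^0$. For $\varepsilon>0$ put $\kappa=\theta_\varepsilon/\varepsilon\in\mathbb Z^3$. Define three multipliers by their action on a Fourier coefficient $W$:
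$$\mathbb E_\varepsilon:W\mapsto W\mathbf 1_{\kappa=0},\qquad P_\varepsilon:W\mapsto\frac{W\kappa\otimes\kappa}{|\kappa|^2},\qquad\Lambda_\varepsilon:W\mapsto\frac{W\kappa}{2\pi i|\kappa|^2}.$$
The last two act on matrix fields and vanish at $\kappa=0$. On each fibre, $\mathbb E_\varepsilon$ is the mean, $P_\varepsilon$ is the orthogonal projection onto gradients, and $\nabla_\xi\Lambda_\varepsilon=P_\varepsilon$.

For $\varepsilon=0$ we take the limits of these symbols. If $(q,l)=0$, use the same formulas with $\kappa=p$. Otherwise $\mathbb E_0$ and $\Lambda_0$ vanish, and $P_0$ acts by $W\mapsto W\theta_0\otimes\theta_0/|\theta_0|^2$.

Write $[\,\cdot\,]$ for the mean over $(\omega,y)\in\mathbb T^d\times Q$. Then $L\in\operatorname{ran}P_0$ exactly when its $0$-equivariant extension is a gradient in $y$ and $[L]$ is the gradient of a periodic function of $a$. In that case $[L]=\nabla_a\Lambda_0L$. If also $L\in\mathcal H^\infty$, then (2) lets us divide by $|\theta_0|$, and
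$$L=\nabla_a\Lambda_0L+\nabla_yv_1,\tag{9}$$
where $v_1\in\mathcal H^\infty$ is $0$-equivariant and depends linearly and continuously on $L$.

**Lemma 4.** *Each $O_\varepsilon\in\{\mathbb E_\varepsilon,P_\varepsilon,\Lambda_\varepsilon,\Lambda_\varepsilon^*\}$ commutes with translations in $b$ and has norm at most $1$ on $\mathcal H^s$. Moreover,*
$$\|(O_\varepsilon-O_0)W\|_s\le C\varepsilon\|W\|_{s+1+\nu}.$$

*Proof.* The first claims are immediate. Fix $(p,q)$ and consider the induced operators on $L^2(Q)$. The vector $\beta=\theta_\varepsilon-\theta_0$ is independent of $l$, and $|\beta|\le C\varepsilon(|p|+|q|)$. The two bases of $L^2(Q)$ differ by the factor $e^{2\pi i\beta\cdot y}=1+O(|\beta|)$. It remains to compare the symbols.

They agree if $(q,l)=0$. Otherwise they differ by at most $C(\varepsilon+|\beta|)/|\theta_0|$. This follows from the formulas if $|\beta|\le|\theta_0|/2$, and from their boundedness if not. By (2), the operators on $L^2(Q)$ differ by at most $C\varepsilon(1+|p|+|q|)^{1+\nu}$. ∎

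### 3.3. A smoothing operator

Choose nonnegative $\varphi_j\in C_c^\infty(\mathbb R^3)$ with $\varphi_j=1$ on $K_j^*$ and $\sum_{k,j}\varphi_j(y-k)=1$. For $\psi\in H^1_{\rm loc}(\mathbb R^3)$, let $\psi_{k,j}$ be the affine function whose value and gradient have the same averages over $k+K_j^*$ as those of $\psi$. Set
$$\mathcal S\psi(y)=\sum_{k,j}\varphi_j(y-k)\,\psi_{k,j}(y).$$
The following properties are immediate.

- $\mathcal S\psi$ is smooth in $y$ and affine on each reference particle.
- $\mathcal S\psi=\psi$ on any reference particle where $\psi$ is affine.
- $\mathcal S\psi=0$ if $\psi$ vanishes on all reference particles.
- $\mathcal S$ fixes affine functions and preserves equivariance.

**Lemma 5.** *For $\varepsilon$-equivariant $\psi$ we have $|\mathcal S\psi|_s\le C(\|\psi\|_s+\|\nabla_y\psi\|_s)$. There are uniformly bounded operators $S_\varepsilon:\mathcal H^s\to\mathcal C^s$, commuting with translations in $b$, such that $\nabla_y\mathcal S\psi=S_\varepsilon\nabla_y\psi$ whenever $\nabla_y\psi$ is $\varepsilon$-equivariant. They satisfy*
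$$|(S_\varepsilon-S_0)W|_s\le C\varepsilon\|W\|_{s+1}.$$

*Proof.* On $\bar Q$, $\mathcal S\psi$ is a finite sum of fixed smooth functions times bounded linear functionals of $\psi\in H^1(Q^+)$, for a fixed cube $Q^+$. This gives the first bound. Since $\nabla\mathcal S$ annihilates constants, Poincaré's inequality gives a finite representation
$$\nabla\mathcal S\psi(y)=\sum_i\beta_i(y)\int_{Q^+}\gamma_i:\nabla\psi\qquad(y\in\bar Q),$$
with $\beta_i$ smooth and $\gamma_i\in L^2$. Define $S_\varepsilon W$ by inserting the $\varepsilon$-equivariant extension of $W$ in place of $\nabla\psi$. Only finitely many shifts $b_k^\varepsilon$ occur, and for these $|b_k^\varepsilon-b_k^0|\le C\varepsilon$. ∎

### 3.4. Frames

A frame maps the reference geometry onto the physical one.

- For $\varepsilon>0$, a *frame* is a map $\Psi(b,y)$ such that $\Psi-a-\varepsilon y$ is $\varepsilon$-equivariant, with $\Psi$ and $G=\nabla_\xi\Psi$ continuous.
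- For $\varepsilon=0$, a *frame* is a smooth pair $(\Phi,\Theta)$, with $\Phi$ as in §2.3 and $\Theta(b,y)-\nabla\Phi(a)y$ $0$-equivariant. We put $G=\nabla_y\Theta$ and $\Psi=\Phi$.

In both cases we require that $J=\det G>0$ and that $G$ be independent of $y$ on each $K_j^*$. Then $\Psi(b,\cdot)$, respectively $\Theta(b,\cdot)$, is a proper local diffeomorphism of $\mathbb R^3$, hence a global one. For $\varepsilon>0$ it maps each fibre diffeomorphically onto $\mathbb T^3$.

A frame is *rigid* if $\delta G\in SO(3)$ on each $K_j^*$. A rigid frame defines a particle configuration on each fibre if $\varepsilon>0$, and a state if $\varepsilon=0$, through
$$\Psi(b,k+c_j+\delta x)=X_{k,j}+\varepsilon R_{k,j}x,\qquad\Theta(b,c_j+\delta x)=Y_j(b)+R_j(b)x\qquad(x\in K_j).$$
For $\varepsilon>0$ the gaps are at least $c\varepsilon/\sup|G^{-1}|$.

**Lemma 6.** *A smooth path of states that starts at an untangled state is given by a smooth path of rigid $0$-frames.*

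*Proof.* Consider a smooth deformation of a field of arrays, with dilations allowed, and denote the derivative along it by a dot. Each body has an affine velocity field $\mathsf v_{k,j}(z)$. Attach to it a smooth cutoff $\beta_{k,j}$ that equals $1$ on the body and is a fixed function, depending only on $j$, of the body's own coordinates. By compactness the supports can be taken disjoint. Put
$$\mathsf V(b,z)=\dot FF^{-1}z+\sum_{k,j}\beta_{k,j}(z)\big(\mathsf v_{k,j}(z)-\dot FF^{-1}z\big).$$
This field is smooth and globally Lipschitz in $z$, and it carries the bodies. It satisfies
$$\mathsf V(a,\omega,z+Fk)=\mathsf V(a,\omega+\alpha k,z)+\dot Fk.$$
Hence the flow $\dot\Theta=\mathsf V(b,\Theta)$ preserves the equivariance of $\Theta-Fy$. Start from $\Theta=y$ at the reference array, reverse the untangling, and then follow the given path. ∎

Let $(\Phi,\Theta)$ be a smooth path of rigid $0$-frames on $[0,T]$. With $\varphi=\sum_j\varphi_j$, define
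$$\bar\Psi_\varepsilon(b,y)=\sum_k\varphi(y-k)\big(\Phi(a+\varepsilon k)+\varepsilon\Theta(b+b_k^\varepsilon,y-k)\big).\tag{10}$$
For $y$ near $\bar Q$, each contributing bracket equals $\Phi(a)+\varepsilon\Theta(b,y)+O(\varepsilon^2)$, by Taylor's formula and equivariance. Write $\bar G_\varepsilon=\nabla_\xi\bar\Psi_\varepsilon$ and $\bar G_0=\nabla_y\Theta$. Then
$$\bar\Psi_\varepsilon=\Phi+O(\varepsilon),\qquad\bar G_\varepsilon=\bar G_0+O(\varepsilon)\tag{11}$$
on $[0,T]\times M\times\bar Q$, with all derivatives. On $K_j^*$ we have exactly $\bar\Psi_\varepsilon=\Phi+\varepsilon\Theta$. Thus $\bar\Psi_\varepsilon$ is a rigid frame for small $\varepsilon$. Its configuration over $b=0$ has centres $\Phi(\varepsilon k)+\varepsilon Y_j(b_k^\varepsilon)$ and orientations $R_j(b_k^\varepsilon)$.

## 4. The Stokes problem in a frame

We now write (1) and (4) as a single equation with parameter $\varepsilon\ge0$.

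Let $\Sigma\subset L^2(Q)^{3\times3}$ consist of the fields that are pointwise multiples of $I$ outside $\bigcup_jK_j^*$ and have the form $Dw$, $w\in H^1(K_j^*)$, on each $K_j^*$. This is the space of Lagrange multipliers. It is closed by Korn's inequality, and it contains $I$. Let $\Pi$ be the orthogonal projection onto $\Sigma$, applied for each $b$.

With $\operatorname{cof}G=JG^{-T}$, define
$$\mathsf AL=2\operatorname{sym}(LG^{-1})\operatorname{cof}G,\qquad\mathsf CL=\Pi(JG^{-1}P_\varepsilon L),\qquad\Xi\sigma=\tfrac13(\mathbb E_\varepsilon\operatorname{tr}\sigma)I.$$
Here $\Xi$ is an orthogonal projection. On pairs consisting of a matrix field $L$ and a $\Sigma$-valued field $\sigma$, set
$$\mathcal L_\varepsilon(G)(L,\sigma)=\big(P_\varepsilon\mathsf AP_\varepsilon L+(1-P_\varepsilon)L+\mathsf C^*\sigma,\ \ \mathsf CL+\Xi\sigma\big).$$
We keep the notation $\mathcal H^s$ for such pairs. This operator is bounded and self-adjoint on $\mathcal H^0$. The equation is
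$$\mathcal L_\varepsilon(G)(L,\sigma)=\big(\Lambda_\varepsilon^*(J\mathsf f),0\big),\qquad\mathsf f=f(t,\Psi)+\sum_jg_j\mathbf 1_{K_j^*},\tag{12}$$
and the associated velocity is
$$v=\Lambda_\varepsilon L-\mathbb E_\varepsilon(J\Lambda_\varepsilon L).$$

**Lemma 7.** *For every frame, $\Xi\mathsf C=0$. If $(L,\sigma)\in\mathcal H^s$ solves (12), then $L=P_\varepsilon L$, and on each $K_j^*$ the matrix $G^{-1}L$ is skew and independent of $y$. If the frame is rigid, then in addition:*

*(i) for $\varepsilon>0$, $v\circ\Psi^{-1}$ is the solution of (1) on every fibre;*

*(ii) for $\varepsilon=0$, $u=v\circ\Phi^{-1}$ solves (4), and $L=\nabla_y(U_A\circ\Theta)$ almost everywhere, with $A=\nabla u(\Phi(a))$.*

*Proof. Change of variables.* First take any $L\in\operatorname{ran}P_\varepsilon$ and put $u=(\Lambda_\varepsilon L)\circ\Psi^{-1}$. If $\varepsilon>0$, then on each fibre $LG^{-1}=\nabla u\circ\Psi$ and $dx=J\,d\xi$.

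If $\varepsilon=0$, fix $a$ and put $F=\nabla\Phi(a)$. The relation $LG^{-1}=H\circ\Theta$ is a bijection between equivariant gradients $L$ and stationary gradients $H$. The map $(\omega,y)\mapsto(\omega,\Theta)$ intertwines the two $\mathbb Z^3$-actions, so it maps fundamental domains to fundamental domains. Hence, for stationary $\psi$,
$$[J\,\psi\circ\Theta]=\det F\,\langle\psi\rangle.$$
The rows of $\operatorname{cof}G$ are divergence-free and those of $L$ are gradients. Parseval's identity therefore gives
$$[L(\operatorname{cof}G)^T]=[L]\,[\operatorname{cof}G]^T.$$
The choice $L=G$ in this identity shows that $[\operatorname{cof}G]=\operatorname{cof}F$. Consequently
$$\langle H\rangle=[L]F^{-1}=\nabla u(\Phi(a)).\tag{13}$$

In both cases $\mathbb E_\varepsilon\operatorname{tr}(JG^{-1}L)=\int\operatorname{div}u\,dx=0$. Since $I\in\Sigma$, this proves $\Xi\mathsf C=0$.

*The constraint.* On $K_j^*$ the field $JG^{-1}L$ is a gradient, so $\Pi$ returns its symmetric part. Thus $\mathsf CL=0$ exactly when $\operatorname{tr}(LG^{-1})=0$ everywhere and $G^{-1}L$ is skew on each $K_j^*$. A skew gradient is constant. For a rigid frame, $G^{-1}L$ is skew on $K_j^*$ if and only if $LG^{-1}$ is.

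*The equation.* Now let (12) hold. Applying $1-P_\varepsilon$ to its first component gives $L=P_\varepsilon L$. Applying $\Xi$ to the second gives $\Xi\sigma=0$, and hence $\mathsf CL=0$. The first component then shows that $L$ minimizes
$$\tfrac12(\mathsf AL,L)-(J\mathsf f,\Lambda_\varepsilon L)\quad\text{over }\operatorname{ran}P_\varepsilon\cap\ker\mathsf C.\tag{14}$$

Assume that the frame is rigid. For $\varepsilon>0$, all operators act fibrewise and all fields are continuous in $b$. So the same argument applies on every fibre, where (14) is the variational form of (1).

For $\varepsilon=0$, by (13), a competitor in (14) consists of a divergence-free $u$ and, for almost every $a$, a competitor $H$ in the cell problem with mean $\nabla u(\Phi(a))$. Since $[J\mathbf 1_{K_j^*}]=|K_j|$, the functional equals
$$\int\langle|\operatorname{sym}H|^2\rangle\,dx-\int(f+\rho g)\cdot u\,dx.$$
The cell minimizers are uniformly bounded by §3.1. In reference coordinates they are measurable in $a$: they are limits of the minimizers with penalized constraints, which are continuous in $a$. We may therefore minimize first over $H$ and then over $u$, which gives (ii).

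In both cases, the constant subtracted in the definition of $v$ makes the mean velocity zero. ∎

The next estimate replaces the method of reflections. It requires no diluteness.

**Proposition 8.** *Let $(\Phi,\Theta)$ be a smooth path of rigid $0$-frames on $[0,T]$. There are $\mu,\varepsilon_0,C>0$ such that $\mathcal L_\varepsilon(G)$ is invertible on $\mathcal H^s$, with inverse of norm at most $C$, whenever $0\le\varepsilon\le\varepsilon_0$ and $|G-\bar G_0(t)|_s\le2\mu$ for some $t\in[0,T]$.*

*Proof. Step 1: the $L^2$ bound for $\varepsilon>0$.* Use the rigid frame $\Psi=\bar\Psi_\varepsilon$. By (11), $G$ and $G^{-1}$ are uniformly bounded, and the gaps are at least $c\varepsilon$. Korn's inequality on $\mathbb T^3$ gives
$$(\mathsf AL,L)\ge c\|L\|_0^2\qquad(L\in\operatorname{ran}P_\varepsilon).\tag{15}$$
We claim that also
$$\|\sigma\|_0\le C\|\mathsf C^*\sigma\|_0\qquad(\Xi\sigma=0).\tag{16}$$

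Work on one fibre. The function $h=(J^{-1}\operatorname{tr}\sigma)\circ\Psi^{-1}$ has mean zero, so we may set $u'=\nabla\Delta^{-1}h$. On a particle with orientation $R$, the field
$$e=(J^{-1}R\sigma R^T)\circ\Psi^{-1}$$
is a symmetric gradient with trace $h$. Hence $e-Du'$ is the symmetric gradient of a divergence-free field on that particle. Extend these fields by Lemma 3, with disjoint supports, and add them to $u'$. The result $u$ satisfies
$$\operatorname{div}u=h,\qquad Du=e\text{ on the particles},\qquad\|\nabla u\|_{L^2}\le C\|\sigma\|_{L^2}.$$
Then $L=\nabla_\xi(u\circ\Psi)$ satisfies $\mathsf CL=\sigma$, so
$$\|\sigma\|_{L^2}^2=(\mathsf C^*\sigma,L)\le C\|\mathsf C^*\sigma\|_{L^2}\|\sigma\|_{L^2}.$$
Integration over $b$ gives (16).

Suppose now that $\mathcal L_\varepsilon(\bar G_\varepsilon)(L,\sigma)=(h_1,h_2)$. Then $(1-P_\varepsilon)L=(1-P_\varepsilon)h_1$ and $\Xi\sigma=\Xi h_2$. The remaining parts $L'=P_\varepsilon L$ and $\sigma'=\sigma-\Xi\sigma$ satisfy
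$$P_\varepsilon\mathsf AL'+\mathsf C^*\sigma'=P_\varepsilon h_1,\qquad\mathsf CL'=(1-\Xi)h_2.$$
By (16) and (15),
$$\|\sigma'\|_0\le C(\|h_1\|_0+\|L'\|_0),\qquad c\|L'\|_0^2\le(h_1,L')-(h_2,\sigma').$$
It follows that
$$\|(L,\sigma)\|_0\le C\|\mathcal L_\varepsilon(\bar G_\varepsilon)(L,\sigma)\|_0.\tag{17}$$

*Step 2: $\varepsilon=0$.* For $(L,\sigma)\in\mathcal H^\infty$, Lemma 4 and (11) let us send $\varepsilon\to0$ in (17). By density, (17) holds for $\varepsilon=0$. A self-adjoint operator that satisfies (17) is invertible. So the inverses exist on $\mathcal H^0$ and are uniformly bounded.

*Step 3: derivatives.* Let $\mathsf T_h$ denote translation by $h$ in $b$. Then
$$\mathsf T_h\,\mathcal L_\varepsilon(\bar G_\varepsilon)^{-1}W=\mathcal L_\varepsilon(\mathsf T_h\bar G_\varepsilon)^{-1}\,\mathsf T_hW.$$
By (11), the map $h\mapsto\mathcal L_\varepsilon(\mathsf T_h\bar G_\varepsilon)$ is smooth in the operator norm of $\mathcal H^0$, with bounds uniform in $\varepsilon$ and $t$. So is its inverse. Differentiating up to $s$ times at $h=0$, for $W\in\mathcal H^\infty$, gives
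$$\|\mathcal L_\varepsilon(\bar G_\varepsilon)^{-1}W\|_s\le C\|W\|_s.$$
This extends to $\mathcal H^s$ by density.

Finally, $\mathcal L_\varepsilon(G)-\mathcal L_\varepsilon(\bar G_\varepsilon)$ has norm at most $C(\mu+\varepsilon)$ on $\mathcal H^s$. A Neumann series completes the proof. ∎

We always take $\mu$ so small that $J$ is bounded below for all such $G$.

## 5. Proof of Theorem 1

### 5.1. Local existence for the limit system

Let $(\Phi^0,\Theta^0)$ be a rigid frame for the initial state, given by Lemma 6, and put $G^0=\nabla_y\Theta^0$. Apply Proposition 8 to the constant path. Equation (12) with $\varepsilon=0$ then defines $L$ and $v$ as smooth functions of $(t,\Phi,G)$, for $(\Phi,G)$ near $(\Phi^0,G^0)$ in $(\mathrm{id}+H^s(\mathbb T^3))\times\mathcal C^s$. Note that $v$ depends only on $a$. By Picard's theorem,
$$\partial_t\Phi=v,\qquad\partial_tG=S_0L$$
has a local solution, which depends smoothly on time and on the initial value.

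This equation commutes with translations in $b$. The translates of the smooth initial value form a smooth family of initial values, so the translates of the solution form a smooth family too. Hence $\Phi$ is smooth, and $L$ is smooth in time with values in $\mathcal H^\infty$.

Take $v_1$ from (9) and set
$$\tilde v=\nabla v(a)\,y+v_1,\qquad\Theta(t)=\Theta^0+\int_0^t\mathcal S\tilde v\,dt'.$$
Then $\nabla_y\tilde v=L$ and $\nabla_y\Theta=G$. Also $\Theta$ is smooth and $\Theta-\nabla\Phi\,y$ is $0$-equivariant. So $(\Phi,\Theta)$ is a frame for a short time.

By Lemma 7, on each reference particle $L=G\Omega$ with $\Omega$ skew and constant in $y$. Therefore $\tilde v$ is affine there, and
$$\partial_t\Theta=\tilde v,\qquad\partial_tG=G\Omega,\qquad\partial_t(GG^T)=0\tag{18}$$
on the reference particles. Thus the frame remains rigid and defines a path of states. Lemma 7(ii) gives (3) and (4). It also gives $\tilde v=U_A\circ\Theta+\text{const}$, so the first identity in (18) is (5).

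### 5.2. Convergence

Take a smooth solution on $[0,T]$ and represent it by rigid frames $(\Phi,\Theta)$ using Lemma 6. Let $(\bar L,\bar\sigma)$ solve (12) for these frames with $\varepsilon=0$, and let $\bar v$ be the associated velocity. Proposition 8 holds for every large $s$, so $(\bar L,\bar\sigma)$ is bounded in $\mathcal H^\infty$, uniformly in time.

Lemma 7(ii) and uniqueness in (4) give $\bar v=u\circ\Phi$. By (5), $\bar L-\partial_t\bar G_0$ is the $y$-gradient of a function that vanishes on all reference particles. Hence
$$\bar v=\partial_t\Phi,\qquad S_0(\bar L-\partial_t\bar G_0)=0.\tag{19}$$

*The unknown.* Let $\mathcal W_\varepsilon$ be the Banach space of $\varepsilon$-equivariant $w\in C^1(\mathbb R^3;H^s(M))$ that are affine in $y$ on each $K_j^*$, with norm
$$\|w\|_{\mathcal W}=|w|_s+|\nabla_\xi w|_s.$$
Let $\|w\|_{\mathcal W}<\mu$ and let $\varepsilon$ be small. Then $\Psi=\bar\Psi_\varepsilon+w$ is a frame, and Proposition 8 applies to its gradient $G$. Let $L,\sigma,v$ be given by (12). They depend smoothly on $(t,w)$.

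*Comparison of the Stokes problems.* Subtracting the two versions of (12) gives
$$\begin{aligned}\mathcal L_\varepsilon(G)(L-\bar L,\sigma-\bar\sigma)={}&\big(\Lambda_\varepsilon^*(J\mathsf f-\bar J\bar{\mathsf f}),0\big)+\big(\mathcal L_\varepsilon(\bar G_0)-\mathcal L_\varepsilon(G)\big)(\bar L,\bar\sigma)\\&+\big((\Lambda_\varepsilon^*-\Lambda_0^*)(\bar J\bar{\mathsf f}),0\big)+\big(\mathcal L_0(\bar G_0)-\mathcal L_\varepsilon(\bar G_0)\big)(\bar L,\bar\sigma),\end{aligned}$$
where $\bar J$ and $\bar{\mathsf f}$ belong to the $0$-frame. The first line on the right is $O(\varepsilon+\|w\|_{\mathcal W})$ in $\mathcal H^s$, by (11) and the product estimate. In the second line, each difference of multipliers acts on a field bounded in $\mathcal H^\infty$, so this line is $O(\varepsilon)$ by Lemma 4. Proposition 8, followed by Lemma 4 for $v$, yields
$$\|L-\bar L\|_s+\|v-\bar v\|_s\le C(\varepsilon+\|w\|_{\mathcal W}).\tag{20}$$

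*The evolution.* Solve in $\mathcal W_\varepsilon$ the ODE
$$\partial_tw=\mathcal S\psi,\qquad\psi=v-\partial_t\bar\Psi_\varepsilon,\qquad w(0)=0.$$
We have $\nabla_\xi\psi=L-\partial_t\bar G_\varepsilon$, so $\|\nabla_y\psi\|_s\le C\varepsilon$. By (11), (19) and (20), $\|\psi\|_s\le C(\varepsilon+\|w\|_{\mathcal W})$. Lemma 5 gives the same bound for $|\mathcal S\psi|_s$.

For the gradient, (19) gives
$$\nabla_\xi\mathcal S\psi=S_\varepsilon(L-\bar L)+S_\varepsilon(\partial_t\bar G_0-\partial_t\bar G_\varepsilon)+(S_\varepsilon-S_0)(\bar L-\partial_t\bar G_0).$$
These terms are controlled by (20), (11) and Lemma 5. Altogether,
$$\|\partial_tw\|_{\mathcal W}\le C(\varepsilon+\|w\|_{\mathcal W}),$$
with $C$ independent of $\varepsilon$. By Gronwall's lemma, for small $\varepsilon$ the solution exists on $[0,T]$ and satisfies $\|w\|_{\mathcal W}\le C\varepsilon$.

*Identification with the particle motion.* By Lemma 7, $v$ is affine on each reference particle, with $\nabla_\xi v=G\Omega$ and $\Omega$ skew. The field $\partial_t\bar\Psi_\varepsilon$ is affine there too. So $\mathcal S\psi=\psi$ there, which means $\partial_t\Psi=v$. As in (18), $GG^T$ is constant in time on the reference particles, and the frame stays rigid.

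By Lemma 7(i), the configuration on every fibre is an exact solution of the particle dynamics. Over $b=0$ it has the initial value prescribed in the theorem. Its gaps are at least $\varepsilon/C$ because $G^{-1}$ is bounded.

*The estimates.* The error $e_{k,j}$ is the average of $w(t,0,\cdot)$ over $k+K_j^*$, and the orientation error is $\delta\nabla_\xi w$ there. Sobolev embedding in $b$ and equivariance give
$$|w|\le C\varepsilon,\qquad|\nabla_yw|\le C\varepsilon^2\qquad\text{on }M\times\mathbb R^3.$$
This proves (6).

On the cell $k+Q$ of the fibre over $0$ we have $\Psi=\Phi(\varepsilon k)+O(\varepsilon)$. By (20), $v$ is within $C\varepsilon$ of $u(\Phi(\varepsilon k))$ in $L^2(k+Q)$. Summing over the cells and changing variables gives $\|u_\varepsilon-u\|_{L^2}\le C\varepsilon$.

Finally, the set $\Phi(\varepsilon k+\varepsilon Q)$ has $\rho$-mass $\varepsilon^3=m/n$. Sending this mass in equal parts to the $m$ centres with index $k$ completes the proof of (7).

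### 5.3. Uniqueness for the limit system

The proof of (6) applies on every fibre $b=(a,\omega)$, with $\varepsilon k$ and $b_k^\varepsilon$ replaced by $a+\varepsilon k$ and $b+b_k^\varepsilon$. Two smooth solutions with the same initial state approximate the same particle motion.

Let $\varepsilon\to0$ with $k,k'$ fixed. The first bound in (6) shows that the solutions have the same $\Phi$ and $R$. The second shows that the difference of their $Y_j$ is independent of $j$ and invariant under $\omega\mapsto\omega+\alpha k$. By (2), it is independent of $\omega$. ∎

## 6. Proof of Theorem 2

In this section, constants depend only on $T,f,g,\Phi^0,c_0$.

### 6.1. The macroscopic equation

Let $\Phi$ be a $C^{1,1/2}$ diffeomorphism and put $F=\nabla\Phi$. Let $\mathbb B(a)$ be a $C^{1/2}$ viscosity field, extended by the identity on multiples of $I$. For $v=u\circ\Phi$ and $q=\varpi\circ\Phi$, equation (4) reads
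$$-\operatorname{div}\Big(\big(2\mathbb B\operatorname{sym}(\nabla vF^{-1})-qI\big)\operatorname{cof}F\Big)=\det F\,f(t,\Phi)+g,$$
$$\operatorname{cof}F:\nabla v=0,\qquad\int v\det F=0.$$
The left sides define an operator from $C^{1,1/2}\times(C^{1/2}/\mathbb R)$ to the product of $\operatorname{div}C^{1/2}$, the mean-zero $C^{1/2}$ functions, and $\mathbb R^3$. It depends smoothly on $(\Phi,\mathbb B)$. For $\mathbb B=1$ it is invertible, by a change of variables and the Schauder estimates for the Stokes system. Thus $v=\mathcal U(t,\Phi,\mathbb B)$ is smooth near every point $(t,\Phi,1)$.

The ODE $\partial_t\Phi=\mathcal U(t,\Phi,1)$ has a global solution $\Phi_*$ starting at $\Phi^0$. Indeed, $\det F$ is conserved, so $\rho$ stays bounded and $u$ stays bounded in $W^{2,6}\subset C^{1,1/2}$. This bounds $\Phi$ and $\Phi^{-1}$ in $C^{1,1/2}$ on bounded time intervals.

By compactness, $\mathcal U$ is bounded and Lipschitz on a neighbourhood of fixed radius of the curve $(t,\Phi_*(t),1)$, $t\le T$. Let $\mathcal F\subset\{\det>0\}$ be a compact neighbourhood of the values of $\nabla\Phi_*$ for $t\le T$.

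### 6.2. The cell problem

Write $Y_j=F(\eta_j+\zeta_j)$, where $F\in\mathcal F$ and
$$|\zeta|_*:=\max_j|\zeta_j|+\max_{i\ne j}\frac{|\zeta_i-\zeta_j|}{d_{ij}}\le\frac12.$$
In this subsection, an $O(\cdot)$ bound also holds for derivatives in $(F,\zeta)$ of any fixed order, with $\zeta$ measured in $|\cdot|_*$.

Since $\lambda=\frac{4\pi}3mr^3$ is small, (8) makes $r/d_{ij}$ small. Counting points in dyadic shells gives
$$\sum_{j:\,0<d_{ij}\le\varrho}d_{ij}^{-2}\le Cm\varrho,\qquad\sum_{j\ne i}d_{ij}^{-3}\le Cm\ell,\qquad\sum_{j\ne i}d_{ij}^{-5}\le Cm^{5/3}.\tag{21}$$

Put $\mathsf k_{ij}(z)=\mathsf k_F(Y_i-Y_j+z)$ for $i\ne j$, and $\mathsf k_{ii}=\mathsf k_F-\mathsf k$. For $|z|\le2r$ and each fixed integer $p\ge0$,
$$\nabla^p\mathsf k_{ij}=O(d_{ij}^{-2-p})\quad(i\ne j),\qquad\nabla^p\mathsf k_{ii}=O(1).\tag{22}$$
Derivatives in $(F,\zeta)$ obey the same bounds, because a unit variation moves the relevant periodic image of $Y_i-Y_j$ by at most $Cd_{ij}$.

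*One ball.* Let $B$ be the unit ball and
$$\mathcal T=\{Dw:w\in H^1(B),\ \operatorname{div}w=0\}\subset L^2(B).$$
Let $\mathbb P$ be the orthogonal projection in $L^2(\mathbb R^3)$ onto symmetric gradients of divergence-free fields. For $\tau\in\mathcal T$, extended by zero, we have $D(\mathsf k*\tau)=-\mathbb P\tau$.

The operator $\Gamma\tau=(\mathbb P\tau)|_B$ on $\mathcal T$ is self-adjoint. It is coercive, since Lemma 3 gives
$$\|\tau\|^2=(\mathbb P\tau,D\tilde w)\le C\|\mathbb P\tau\|\,\|\tau\|.$$
The classical solution for a sphere in a straining flow (see [11, §2]) says that $\Gamma E=\frac25E$ for constant $E\in\mathrm{Sym}_0$.

*The corrector.* We use the method of reflections within one cell. Let $|E|=1$ and seek $U_E=Ez+\chi$ with
$$\chi=\mathsf k_F*\sum_j\tau_j\Big(\frac{\cdot-Y_j}r\Big),\qquad\tau_j\in\mathcal T.$$
For $x\in B$,
$$\chi(Y_i+rx)=r(\mathsf k*\tau_i)(x)+r^3\sum_j\int_B\mathsf k_{ij}(r(x-x'))\tau_j(x')\,dx'.\tag{23}$$
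By its equation, $D\chi$ is orthogonal to $D\chi'$ for every periodic divergence-free $\chi'$ that is rigid on the balls. So $Ez+\chi$ solves the cell problem as soon as $E+D\chi=0$ on the balls. This condition reads
$$\Gamma\tau_i-(\mathcal K\tau)_i=E,\qquad(\mathcal K\tau)_i(x)=r^3\sum_j\int_BD\mathsf k_{ij}(r(x-x'))\tau_j(x')\,dx'.$$
By (21) and (22), $\mathcal K=O(\lambda\ell)$ as an operator on $\mathcal T^m$ with the maximum norm. For small $\lambda\ell$ the solution is therefore smooth in $(F,\zeta)$, and
$$\tau_i=\tfrac52E+\tfrac52\Gamma^{-1}(\mathcal KE)_i+O(\lambda^2\ell^2).\tag{24}$$

*The viscosity.* Testing the equation of one corrector with another gives
$$\mathbb B(F,\zeta)E=E+\frac{r^3}{\det F}\sum_i\int_B\tau_i.$$
Insert (24), and use $\int_B\Gamma^{-1}\psi=\frac52\int_B\psi$, which follows from self-adjointness. Expand $D\mathsf k_{ij}$ at $0$. The linear term has integral zero over $B\times B$. By (21), the quadratic remainder contributes $O(r^8m^{8/3})=O(\lambda^{8/3})$. Hence
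$$\mathbb B(F,\zeta)=1+\tfrac52\phi+\tfrac{25}4\phi^2\,\mathbb M(F,\zeta)+O(\lambda^{8/3}+\lambda^3\ell^2),\tag{25}$$
where
$$\mathbb M(F,\zeta)=\frac{\det F}{m^2}\sum_{i,j}D\mathsf k_{ij}(0)=O(\ell),\qquad\mathbb M(F,0)=\mathbb M(F).$$

*The particle velocities.* Let $V_i(F,\zeta)E$ be the average of $\chi$ over the $i$-th ball. We claim that
$$(V_iE)_i=O(\lambda\ell)\quad\text{in the norm }|\cdot|_*.\tag{26}$$
A constant $\tau_i$ generates an odd field. So the first term of (23) has average $O(r\lambda\ell)$, which suffices because $r\le d_{ij}$. The second term is $O(\lambda)$ by (21).

It remains to compare the second term for two indices $i\ne i'$. Put $\varrho=d_{ii'}$. The indices $j$ with $d_{ij}\le10\varrho$ contribute $O(r^3(1+m\varrho))=O(\lambda\varrho)$ to each of the two sums. For the other indices, the mean value theorem gives
$$\mathsf k_{ij}-\mathsf k_{i'j}=O(\varrho\,d_{ij}^{-3}),$$
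so they contribute $O(\lambda\ell\varrho)$ to the difference. This proves (26).

### 6.3. Conclusion

With $F=\nabla\Phi$, consider the system
$$\partial_t\Phi=\mathcal U\big(t,\Phi,\mathbb B(F,\zeta)\big),\qquad\partial_t\zeta_j=F^{-1}V_j(F,\zeta)\operatorname{sym}(\partial_tF\,F^{-1}),$$
with initial value $(\Phi^0,0)$. After the first equation is substituted into the second, this is a smooth ODE in $C^{1,1/2}\times C^{1/2}$, where the second norm is built on $|\cdot|_*$.

As long as the solution stays in a fixed small neighbourhood of $(\Phi_*,0)$, estimates (25) and (26) give
$$\|\mathbb B-1\|_{C^{1/2}}\le C\lambda,\qquad\|\partial_t\zeta\|_{C^{1/2}}\le C\lambda\ell.$$
Gronwall's lemma then gives
$$\|\Phi-\Phi_*\|_{C^{1,1/2}}\le C\lambda,\qquad\|\zeta\|_{C^{1/2}}\le C\lambda\ell.\tag{27}$$
For small $\lambda\ell$ the solution cannot leave the neighbourhood, so it exists on $[0,T]$. The translation argument of §5.1 shows that it is smooth.

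With $A=\partial_tF\,F^{-1}$, we have
$$\partial_t(Fk+Y_j)=A(Fk+Y_j)+V_j\operatorname{sym}A,$$
which is the value of $U_A$ at that centre. Define $R_j$ by $\partial_tR_j=\Omega_jR_j$, where $\Omega_j$ is the skew matrix $\nabla U_A$ on the $j$-th ball. We obtain a smooth solution of (3)–(5) on $[0,T]$.

The same argument constructs $\Phi_1$ and $\Phi_2$, whose vector fields are uniformly Lipschitz near $\Phi_*$. By (25) and (27),
$$\|\mathbb B(F,\zeta)-\mathbb B_1(F)\|_{C^{1/2}}\le C\lambda^2\ell,\qquad\|\mathbb B(F,\zeta)-\mathbb B_2(F)\|_{C^{1/2}}\le C(\lambda^{8/3}+\lambda^3\ell^2).$$
Gronwall's lemma gives the corresponding bounds for $\Phi-\Phi_i$ and $\partial_t(\Phi-\Phi_i)$ in $C^{1,1/2}$, and hence for $u-u_i$ in $L^\infty$. Theorem 1(b) completes the proof. ∎

## 7. The microstructure cannot be eliminated

**The order $\lambda^2$ is sharp.** The symbol of $\mathbb P$ is a projection of rank two. Therefore $\operatorname{tr}D\mathsf k=0$ away from the origin, and $\operatorname{tr}D\mathsf k_F=2/\det F$ away from the lattice. It follows that $\operatorname{tr}\mathbb M(F)=2$.

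Fix the points $\eta_j$. By averaging over rotations and by density of rational directions, there are $p\in\mathbb Z^3$ and $e\perp p$ such that $E=\operatorname{sym}(e\otimes p)$ satisfies $E:\mathbb M(I)E>0$. Take $\Phi^0=\mathrm{id}$, $g=0$ and $f=-\Delta u_*$, where $u_*=e\sin(2\pi p\cdot x)$. At $t=0$,
$$\int f\cdot(u_1-u_2)=2\int Du_1:(\mathbb B_2-\mathbb B_1)Du_2=\tfrac{25}2\lambda^2\int Du_*:\mathbb M(I)Du_*+O(\lambda^3).$$
The leading term is positive. By the case $i=2$ of Theorem 2, the error of Einstein's model is at least $c\lambda^2$ for small $\lambda$.

**The viscosity is not a function of the volume fraction.** Take $d=0$, $m=1$ and a ball of radius $r<\frac12$. Strain the cubic array by
$$F=\operatorname{diag}(\beta,\beta^{-1/2},\beta^{-1/2}),\qquad\beta=2r+h\le1,\quad h>0.$$
This leaves the volume fraction unchanged. Let $E=\operatorname{diag}(-2,1,1)$ and $U=U_E$.

Consider a line parallel to the first axis, at distance $\varrho<r$ from the centres. Over one period, $\partial_1U_1$ has integral $-2\beta$. It vanishes outside the gap between the balls, whose length is at most $h+2\varrho^2/r$. By the Cauchy–Schwarz inequality,
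$$E:\mathbb B(Z)E\ge4\beta^2\int_0^r\frac{2\pi\varrho\,d\varrho}{h+2\varrho^2/r}=2\pi r\beta^2\log\Big(1+\frac{2r}h\Big).$$
So at fixed volume fraction the viscosity depends on the accumulated strain, and it is unbounded as $h\to0$.

## References

1. X. Blanc, C. Le Bris, P.-L. Lions, Stochastic homogenization and random lattices, *J. Math. Pures Appl.* 88 (2007).
2. J. F. Brady, G. Bossis, Stokesian dynamics, *Annu. Rev. Fluid Mech.* 20 (1988).
3. D. Cioranescu, A. Damlamian, G. Griso, The periodic unfolding method in homogenization, *SIAM J. Math. Anal.* 40 (2008).
4. M. Duerinckx, Semi-dilute rheology of particle suspensions: derivation of Doi-type models, arXiv:2302.01466.
5. M. Duerinckx, A. Gloria, Corrector equations in fluid mechanics: effective viscosity of colloidal suspensions, *Arch. Ration. Mech. Anal.* 239 (2021).
6. M. Duerinckx, A. Gloria, On Einstein's effective viscosity formula, arXiv:2008.03837.
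7. M. Duerinckx, A. Gloria, Effective viscosity of semi-dilute suspensions, *Séminaire Laurent Schwartz* (2021–2022), Exposé III; arXiv:2301.00165.
8. M. Duerinckx, A. Gloria, Batchelor's formula and infrared renormalization for sedimentation, arXiv:2607.09995.
9. D. Ebin, J. Marsden, Groups of diffeomorphisms and the motion of an incompressible fluid, *Ann. of Math.* 92 (1970).
10. D. Gérard-Varet, M. Hillairet, Analysis of the viscosity of dilute suspensions beyond Einstein's formula, *Arch. Ration. Mech. Anal.* 238 (2020).
11. D. Gérard-Varet, R. M. Höfer, Mild assumptions for the derivation of Einstein's effective viscosity formula, *Comm. Partial Differential Equations* 46 (2021).
12. H. Hasimoto, On the periodic fundamental solutions of the Stokes equations and their application to viscous flow past a cubic array of spheres, *J. Fluid Mech.* 5 (1959).
13. R. M. Höfer, Sedimentation of inertialess particles in Stokes flows, *Comm. Math. Phys.* 360 (2018).
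14. R. M. Höfer, A. Mecherbet, R. Schubert, Non-existence of mean-field models for particle orientations in suspensions, arXiv:2210.15382.
15. R. M. Höfer, R. Schubert, The influence of Einstein's effective viscosity on sedimentation at very small particle volume fraction, *Ann. Inst. H. Poincaré C* 38 (2021); arXiv:2008.04813.
16. J.-L. Joly, G. Métivier, J. Rauch, Coherent and focusing multidimensional nonlinear geometric optics, *Ann. Sci. École Norm. Sup.* 28 (1995).
17. T. Lévy, E. Sanchez-Palencia, Suspension of solid particles in a Newtonian fluid, *J. Non-Newtonian Fluid Mech.* 13 (1983).
18. A. Mecherbet, Sedimentation of particles in Stokes flow, *Kinet. Relat. Models* 12 (2019).
19. J. Moser, On the volume elements on a manifold, *Trans. Amer. Math. Soc.* 120 (1965).
20. M. A. Peter, Homogenisation in domains with evolving microstructure, *C. R. Mécanique* 335 (2007).
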